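\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\swapnumbers
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{examples}{Examples}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\divg}{div}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title{Toric Einstein metrics on compact orbifolds}
\author{Claude}
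\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a Minkowski problem for compact toric Einstein metrics in dimension
four. For arbitrary isotropy data, the areas of the invariant spheres, weighted
by their cone angles, can be prescribed if and only if they satisfy the subspace
concentration condition of convex geometry. We deduce that a compact toric
$4$-orbifold carries an Einstein metric of positive scalar curvature whenever its
isotropy data satisfy explicit triangle inequalities. For instance, the data may be
vertices of any centrally symmetric convex lattice polygon, taken in any order and
with repetitions. No selfduality or complex structure is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

A Riemannian $4$-orbifold is toric if a $2$-torus acts on it effectively by
isometries, and Einstein if $\mathrm{Ric}=\Lambda g$. The orbit space of a compact
simply connected toric $4$-orbifold $X$ is a polygon. Its edges $C_1,\ldots,C_k$
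carry labels $v_j\in\Z^2$, defined up to sign, which determine $X$
\cite{OR,HS}. The direction of $v_j$ is that of the circle fixing the
\emph{exceptional surface} $S_j$ over $C_j$, and its divisibility is the order of
the orbifold group along $S_j$. We read indices modulo $k$ and put
$\Delta_{i,j}=\det(v_i,v_j)$. Every list with all $\Delta_{j,j+1}\neq0$ defines a
compact toric orbifold, and these are the orbifolds we consider.

Calderbank and Singer \cite{CS} found which of them admit selfdual Einstein
metrics. The intersection form must be definite, and
\begin{equation}\label{local}
|\Delta_{j-1,j+1}|<|\Delta_{j-1,j}|+|\Delta_{j,j+1}|\qquad\text{for all }j.
\end{equation}
Their proof depends on the fact, due to Calderbank and Pedersen \cite{CP}, that a
toric selfdual Einstein metric is given by a solution of a linear equation on the
hyperbolic plane.

Without selfduality the problem is nonlinear, and the first compact simply connected
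toric Einstein manifolds which are neither selfdual nor Hermitian were found only
this year, by Ozuch \cite{Oz}, Li--Sun \cite{LS}, Broder--Lafuente \cite{BL} and
Chu--Stern \cite{ChS}. The most general result is that of Li and Sun. By gluing and a
virtual count they treat the smooth manifolds whose labels are among $(1,0)$,
$(0,1)$ and $(1,1)$, and this is enough to determine the diffeomorphism types of
toric Einstein manifolds. All four constructions use special isotropy data. Li and
Sun report that they first tried to construct metrics with cone singularities by
prescribing fluxes through the edges, and that they set this problem aside. Our first
theorem solves it.

Let $v_1,\ldots,v_k\in\R^2$, with $k\geq2$ and $\Delta_{j,j+1}\neq0$. We consider
\emph{toric cone metrics}, whose angle around $S_j$ is a constant multiple
$\beta_j>0$ of the orbifold angle (see \S\ref{cone}). If $\rho$ is the area element
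of the orbits, the \emph{flux} through $C_j$ is $\int_{C_j}|d\rho|$. For integral
labels this is $(2\pi)^{-2}$ times the product of the area of $S_j$ and the cone
angle around it. Given $\phi_1,\ldots,\phi_k>0$ with sum $1$, and a line
$L\subset\R^2$, let $\phi(L)$ be the sum of the $\phi_j$ with $v_j\in L$.

\begin{result}\label{thma}
There is an Einstein toric cone metric with labels $v_j$ and fluxes proportional to
$\phi_j$ if and only if either
\begin{enumerate}
\item[(i)] $\phi(L)<\frac12$ for every line $L$, or
\item[(ii)] the $v_j$ lie on two lines, each having $\phi(L)=\frac12$.
\end{enumerate}
The scalar curvature of any such metric is positive.
\end{result}

We call $\phi$ \emph{admissible} if (i) or (ii) holds. Admissible fluxes exist for
every list of labels.

\begin{proof}
We give the argument here and prove the propositions it uses in sections 1--4.
Write the metric as $h+\rho\Phi$, where $h$ is the metric on the polygon and $\Phi$
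takes values in the hyperbolic plane $\cH^2$ of unimodular positive quadratic forms.
The Einstein equation implies that $\Delta_h\rho=-2\Lambda\rho$, so $\Lambda>0$, and
that $\Phi$ is harmonic with weight $\rho$. Admissibility is then forced by the
convexity of Busemann functions (Proposition~\ref{necessary}).

For the converse we identify the polygon conformally with the unit disc and take
the volume density $m=-\Delta\rho$ as the unknown. It determines $\rho$, and then the
fluxes determine the positions of the corners. If $\phi$ is admissible, there is a
harmonic map $\Phi$ with the required behaviour on each edge
(Proposition~\ref{harmonic}). From $\rho$ and $\Phi$ we recover a conformal factor, and
hence a new density. This defines a compact map whose fixed points solve the Einstein
equation (Proposition~\ref{fixed}) and are cone metrics
(Proposition~\ref{regular}).

To compute the degree we multiply the metric of $\cH^2$ by $t\in[0,1]$. The main
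estimate is that, for any solution with $\Lambda=\frac34$ and any $t$, the metric
\[
\hat h=\bigl(1+|d\log\rho|_h^2\bigr)h
\]
is complete with curvature between $-\frac98$ and $-1$. The Schwarz lemma then bounds
$m$ independently of $t$, of the fluxes, and of the labels
(Proposition~\ref{apriori}). At $t=0$ the labels disappear from the problem, and
there is one solution, which is nondegenerate. So the degree is $\pm1$
(Proposition~\ref{degree}) and a solution exists at $t=1$.
\end{proof}

To obtain an orbifold metric we must choose the fluxes so that all the $\beta_j$ are
equal. This can be done if \eqref{local} is supplemented by its weak analogue for
longer runs of edges.

\begin{result}\label{thmb}
Let $X$ be the compact toric $4$-orbifold with labels $v_1,\ldots,v_k$. If $X$ admits
a toric Einstein metric, then \eqref{local} holds. Conversely, suppose that
\eqref{local} holds, and that whenever $2<l-i<k$,
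\begin{equation}\label{chain}
|\Delta_{i,l}|\leq|\Delta_{i,j}|+|\Delta_{j,l}|
\qquad\text{for at least one $j$ with } i<j<l.
\end{equation}
Then $X$ admits a toric Einstein metric of positive scalar curvature.
\end{result}

\begin{proof}
The first assertion follows by integrating the curvature over $S_j$, as in
\S\ref{surfaces}, and using the sign given by Proposition~\ref{apriori}.

For the converse, the nonvanishing of the degree lets us vary the fluxes as well. For
each small $\eps$ we find a solution with all $\phi_j\geq\eps$, in which every edge
with $\phi_j>\eps$ has the largest value of $\beta_j$. If some $\phi_j$ equals $\eps$
as $\eps\to0$, then a run of edges shrinks to a point. A minimum principle
(Proposition~\ref{minimum}) bounds the angles inside the run from below by those at
its ends. By \eqref{chain} this bound is attained, which forces a blow-up of the run
to be half conformally flat, and this contradicts \eqref{local}. Hence the $\beta_j$
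are equal for small $\eps$ (Proposition~\ref{equal}). Multiplying the metric on the
orbits by a constant makes them all $1$.
\end{proof}

\begin{rems}
For a selfdual metric, $\hat h$ is the hyperbolic metric and $\rho^{-1/2}$ is the
eigenfunction of \cite{CP}. The fluxes are then proportional to the areas of the
triangles joining the origin to the edges of the polygon
$\{\xi:|\xi(v_j)|\leq\beta_j\}$. So Theorem~\ref{thma} is a nonlinear extension of
the existence theorem for the even logarithmic Minkowski problem in the plane
\cite{St,BLYZ}. Admissibility is the subspace concentration condition of \cite{BLYZ}.

We do not prove uniqueness in either theorem, and we do not claim that \eqref{chain}
is necessary. In each of the following cases, however, it is automatic, and so
\eqref{local} is necessary and sufficient.
\end{rems}

\begin{examples}
Suppose the $v_j$ are unit vectors for some norm on $\R^2$. Then \eqref{chain} follows
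from the identity $\Delta_{i,l}v_j=\Delta_{j,l}v_i+\Delta_{i,j}v_l$. If they are
vertices of a centrally symmetric convex polygon, then \eqref{local} holds too.
Thus \emph{any cyclic sequence of vertices of such a lattice polygon, with consecutive
terms independent, defines an Einstein orbifold}. Its singularities are isolated if the
vertices are primitive. Going halfway round the polygon in order gives the orbifolds
of \cite{CS}. Arbitrary sequences in the hexagon with vertices $\pm(1,0)$, $\pm(0,1)$,
$\pm(1,1)$ give the manifolds of \cite{LS,Oz,BL,ChS}.

On finitely many rational lines one can always choose lattice points in strictly convex
position. So \emph{every} compact simply connected toric $4$-orbifold becomes Einstein
after a change of the orders of the orbifold groups along its exceptional surfaces.

Finally, let $X$ be a manifold on which some circle in the torus acts semifreely. In a
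suitable basis each label is $\pm(0,1)$ or $\pm(1,n_j)$. If one of $v_i,v_l$ is
$\pm(0,1)$, then \eqref{chain} holds with $j=i+1$. Otherwise it holds for any $j$ with
$v_j\neq\pm(0,1)$. Hence \emph{$X$ has a toric Einstein metric if and only if every
exceptional surface has self-intersection $0$ or $\pm1$}. The labels
\[
(1,0),\ (1,1),\ (0,1),\ (1,0),\ (1,-1),\ (0,1)
\]
give an Einstein metric on $2\C P^2\#2\overline{\C P}{}^2$ with four distinct isotropy
circles. Inserting $(0,1)$ after each term of
$(1,0),(1,1),\ldots,(1,n),(1,n-1),\ldots,(1,1)$ gives smooth Einstein manifolds with
$n+2$ of them.
\end{examples}

Section 1 contains the reduced equations and the identities we need. Section 2 treats
the harmonic maps, and section 3 the regularity and the a priori bound. The fixed point
problem is set up in section 4, and the cone angles are adjusted in section 5.

\numberwithin{equation}{section}

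\section{The reduced equations}

\subsection{Cone metrics}\label{cone}
Let $W$ be a closed disc whose boundary is divided into edges $C_1,\ldots,C_k$. Consider
metrics $g=h+G$ on $W^\circ\times\R^2$, where $h$ is a metric on $W^\circ$ and $G$ is a
family of positive quadratic forms on $\R^2$. We call $g$ a toric cone metric if there
are constants $\beta_j>0$ with the following property. Near each boundary point,
divide $\R^2$ by a lattice with a basis containing $2\pi v_j/\beta_j$ for each edge
through the point, and collapse the corresponding circles over these edges. Then $g$
extends smoothly to the resulting $4$-manifold. For integral labels with $\beta_j=1$ this
gives a smooth toric orbifold with the labels of $X$, which is equivariantly
diffeomorphic to $X$ by \cite{HS}. Any toric Einstein metric on $X$ has this form, because
its twist scalars are constant and vanish on the edges (cf.~\cite{Liu}).

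Write $G=\rho\Phi$ with $\det\Phi=1$, and give $\cH^2$ the metric
$\frac12\operatorname{tr}(\Phi^{-1}d\Phi)^2$, of curvature $-1$. A line $\R v$ is an ideal
point of $\cH^2$, with Busemann function $\ell_v(\Phi)=\log\Phi(v,v)$. We put
\[
s=|d\log\rho|^2_h,\qquad \psi_v=\log\bigl(s\,G(v,v)\bigr).
\]
Then $\psi_{v_j}\to\log\beta_j^2$ on the interior of $C_j$.

\subsection{A family of equations}
Let $h=e^{2\nu}|dz|^2$. The symbols $\nabla$, $\Delta$ and $\divg$ refer to $|dz|^2$
unless stated otherwise. For $t\in[0,1]$ consider the system
\begin{gather}
-\Delta\rho=m:=\tfrac32\rho e^{2\nu},\qquad \divg(\rho\nabla\Phi)=0,\label{E1}\\
q:=\rho_{zz}-2\nu_z\rho_z-\frac{\rho_z^2}{2\rho}
+\frac t2\rho\langle\Phi_z,\Phi_z\rangle=0,\label{E2}\\
\cK:=\Delta\nu+\tfrac14\bigl(t|\nabla\Phi|^2-|\nabla\log\rho|^2\bigr)=0.\label{E3}
\end{gather}
The divergence in \eqref{E1} uses the connection of $\cH^2$, and we then say that $\Phi$ is
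\emph{$\rho$-harmonic}. For $t=1$ the system is the equation $\mathrm{Ric}=\frac34g$; see
\cite[\S2]{BL}.

Assume only \eqref{E1}. Then
$(\rho\langle\Phi_z,\Phi_z\rangle)_{\bar z}=-\frac14\rho_z|\nabla\Phi|^2$, which gives
\begin{equation}\label{bianchi}
q_{\bar z}=-\tfrac12\cK\rho_z.
\end{equation}
Put $Y=\rho^{3/2}s=\rho^{-1/2}e^{-2\nu}|\nabla\rho|^2$. Where $d\rho\neq0$, put
$\eta=t\rho\Real\bigl(\langle\Phi_z,\Phi_z\rangle\,dz/\rho_z\bigr)$ and
\begin{equation}\label{sigma}
\sigma:=dY+Y\eta+\tfrac32\rho^{1/2}d\rho
=Y\Bigl(d\log Y+\eta+\frac{m\,d\rho}{|\nabla\rho|^2}\Bigr)
=2Y\Real\frac{q\,dz}{\rho_z}.
\end{equation}
The same formula for the $\bar z$ derivative gives
$d\eta=m|\nabla\rho|^{-2}d\rho\wedge\eta$, and so
\begin{equation}\label{transport}
d\sigma=\sigma\wedge\eta.
\end{equation}

\subsection{Curvature identities}
Take a solution of \eqref{E1}--\eqref{E3}. Until \S\ref{surfaces}, derivatives and norms
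refer to $h$ and to $t$ times the metric of $\cH^2$. Use oriented orthonormal frames to
write vectors as complex numbers, let $D=\nabla_1-i\nabla_2$, and put
\[
P=\bar D\log\rho,\quad a=\bar D\Phi,\quad b=D\Phi,\quad A=|a|^2,\quad B=|b|^2.
\]
Thus $s=|P|^2$. For $t=0$ we set $a=b=0$. If $K$ is the curvature of $h$, the system reads
\begin{equation}\label{frame}
\begin{gathered}
DP=-s-\tfrac32,\qquad \bar DP=-\tfrac12(P^2+a\bar b),\\
Da=\bar Db=-\tfrac12(\bar Pa+Pb),\qquad 8K=A+B-2s.
\end{gathered}
\end{equation}
Let $N_+=A-s-1$, $N_-=B-s-1$ and $\cL=\Delta_h+3P\cdot\nabla$. For $t=1$ the first identity
below is in \cite[\S2]{BL}; related identities are used in \cite{LS}.

\begin{prop}\label{identities}
For $t>0$,
\begin{equation}\label{bochner}
\cL N_+=3N_++\tfrac34N_+^2+|\bar Da+Pa|^2+\frac{1-t}{2t}A(A-B),
\end{equation}
and likewise for $N_-$, with $a$ and $\bar b$ interchanged. For all $t$, the curvature of
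$\hat h=(1+s)h$ is
\begin{equation}\label{khat}
\hat K=-1-\frac{N_+N_-}{8(1+s)^3}.
\end{equation}
Where $P\neq0$, in a frame of the target whose first vector is the gradient of $\ell_v$,
we have for $t=1$
\begin{equation}\label{dpsi}
\bar D\psi_v=-\frac{(P-a)(P-\bar b)}{2P}-\frac{3P}{2s}.
\end{equation}
\end{prop}

\begin{proof}
Let $R=\Real(P^2\bar ab)$. From \eqref{frame},
\begin{equation}\label{ds}
\bar Ds=-\tfrac32(1+s)P-\tfrac12\bar Pa\bar b.
\end{equation}
Together with $\bar D\ell_v(\Phi)=\frac12(a+\bar b)$, this gives \eqref{dpsi}. We also find
\begin{align*}
\bar DDa&=\tfrac14(3s+3+B)a+\tfrac12P^2b-\tfrac12\bar P\bar Da,\\
P\cdot\nabla A&=\Real(\bar P\bar a\bar Da)-\tfrac12(sA+R).
\end{align*}
The target has curvature $-1/t$, so the Bochner formulae are
\begin{align*}
\Delta_hs&=|DP|^2+|\bar DP|^2-2P\cdot\nabla s+2Ks,\\
\Delta_hA&=|Da|^2+|\bar Da|^2+2\Real(\bar a\bar DDa)+2KA+A(A-B)/2t.
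\end{align*}
On substituting, the terms in $R$ cancel and we obtain
\begin{align*}
\cL s&=-\tfrac14s^2+\tfrac32s+\tfrac94+\tfrac14AB+2Ks,\\
\cL A&=|\bar Da+Pa|^2+\tfrac14s(B-3A)+\tfrac32A+\tfrac12AB+2KA+A(A-B)/2t.
\end{align*}
The difference is \eqref{bochner}. Finally
$4|\nabla s|^2=9s(1+s)^2+6(1+s)R+sAB$, so
\[
(1+s)\Delta_h\log(1+s)=2s^2+\tfrac{15}4s+\tfrac94+2Ks+\frac{AB}{4(1+s)}.
\]
Now \eqref{khat} follows from $(1+s)\hat K=K-\frac12\Delta_h\log(1+s)$.
\end{proof}

We shall also meet Ricci-flat limits of rescaled solutions with $t=1$. For these,
$N_+=A-s$ and $N_-=B-s$, and the terms $3N_+$ in \eqref{bochner} and $3P/2s$ in
\eqref{dpsi} are absent.

\subsection{Exceptional surfaces}\label{surfaces}
Let $g$ be an Einstein toric cone metric near a closed edge $C_j$, with $\Lambda=\frac34$
or $\Lambda=0$. We use two local facts from \cite[\S2]{BL}. For a suitable orientation, the
selfdual and antiselfdual parts of the area form of $h$ are eigenvectors of $W^\pm$ with
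eigenvalues $\frac14N_\pm$. Moreover $\cL N_\pm=4\Lambda N_\pm+8|W^\pm|^2$, so $W^\pm$
vanishes if $N_\pm$ vanishes identically.

The surface $S_j$ is totally geodesic. Along it $W^\pm$ commutes with rotation of the normal
plane, so its eigenvalues are $\frac14N_\pm$, $\frac14N_\pm$ and $-\frac12N_\pm$, the last
belonging to the tangent plane. Hence the sum and difference of the tangent and normal
curvatures of $S_j$ are $\frac13\Lambda-\frac12N_\pm$. Their integrals are determined by the
weights at the two corners, as in the formulae of \cite{CS} for the Euler characteristic and
self-intersection, applied to the vectors $v_j/\beta_j$. Up to a positive factor and the order
of the signs,
\begin{equation}\label{gauss}
\int_{S_j}\bigl(\tfrac13\Lambda-\tfrac12N_\pm\bigr)
=|\Delta_{j-1,j}|\beta_{j+1}+|\Delta_{j,j+1}|\beta_{j-1}\pm|\Delta_{j-1,j+1}|\beta_j.
\end{equation}
In particular, $N_\pm\leq0$ and $\Lambda>0$ imply \eqref{local} for an orbifold metric.

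\section{Harmonic maps}

Harmonic maps with singularities of the kind below have long been used for the Ricci-flat
equation, where $\rho$ is a coordinate \cite{We,LS0}. In the compact case a stability
condition appears, much as in the theory of harmonic metrics on flat bundles \cite{Co}.

\subsection{Weights and models}\label{weights}
Let $\D$ be the unit disc. Near its boundary we use the coordinate $w=x+iy$ with $z=e^{iw}$.
Let $\cB$ be the Banach space of continuous functions $m$ on $\D$ such that $(1-|z|)^{1/4}m$
tends to zero at the boundary, with norm $\sup(1-|z|)^{1/4}|m|$. For $m\in\cB$ let $\rho$
solve $-\Delta\rho=m$ with zero boundary values. The Green function estimates give
$\|\rho\|_{C^{1,3/4}(\bar\D)}\leq C\|m\|$. We work in the closure of the open set
\[
\cU=\Bigl\{m\in\cB:\ \|m\|<100,\ \inf\frac{\rho}{1-|z|}>\frac14\Bigr\}.
\]
There $\tilde\rho=\rho/y$ is bounded above and below near the boundary, and
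$|\nabla\tilde\rho|\leq Cy^{-1/4}$. Fix $y_0$ so small that for all $m\in\bar\cU$ and $y\leq2y_0$,
\[
\rho_y\geq\tfrac18,\qquad\rho\leq\tfrac12,\qquad\divg(\rho\nabla y^{3/4})\geq C^{-1}y^{-1/4}.
\]
Let $\Gamma$ be the circle $y=y_0$ and $\D_0$ the disc inside it. Put $\rho_1(x)=\rho_y(x,0)$.
Given $\phi$, we divide $\partial\D$ into edges, starting at $x=0$, so that
\[
\int_{C_j}\rho_1\,dx=\phi_j\oint\rho_1\,dx.
\]
The length of $C_j$ is uniformly comparable to $\phi_j$.

Rotate the half-plane $y>0$ about its boundary. Then $y^{-1}\divg(\rho\nabla\,\cdot\,)$ becomes a
uniformly elliptic operator in divergence form on axisymmetric functions on $\R^3$. The axis has
capacity zero, so bounded subsolutions extend across it. Also $y^{-5/4}\in L^p_{\rm loc}(\R^3)$
for some $p>\frac32$. We may therefore use the local maximum principle \cite[Theorem 8.17]{GT} up
to the boundary, with errors of this size. In the same way the whole disc lifts to $S^3$.

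A unimodular basis $\xi_1,\xi_2$ of $(\R^2)^*$ gives Fermi coordinates on $\cH^2$,
\[
\Phi=\cosh T\,(e^U\xi_1^2+e^{-U}\xi_2^2)+2\sinh T\,\xi_1\xi_2,
\]
in which the metric is $dT^2+\cosh^2T\,dU^2$. A $\rho$-harmonic map satisfies
\begin{equation}\label{fermi}
\divg(\rho\nabla\sinh T)=\rho|\nabla\Phi|^2\sinh T,\qquad\divg(\rho\cosh^2T\,\nabla U)=0.
\end{equation}
A \emph{flat model} is a map with $T=0$ and $U=U_0$, where, up to a translation in $x$,
\[
U_0=\log y\qquad\text{or}\qquad U_0=\log\frac{y}{|w|+x}.
\]
The first describes an edge with label in $\ker\xi_2$. The second describes a corner between edges
with labels in $\ker\xi_1$ and $\ker\xi_2$. Both come from flat metrics with $\rho=y$, and both have
$|\nabla U_0|=1/y$. We say that $\Phi$ is \emph{adapted} at a boundary point if near that point it
is at bounded distance from a flat model with the correct labels.

For an Einstein toric cone metric, isothermal coordinates on the reflected polygon show that $m$ is
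bounded and $\Phi$ is adapted everywhere. (At a corner, $w$ is the square of such a coordinate.) The
next two propositions use only the bounds on $\rho$ stated above, with arbitrary constants, so they
apply to such metrics. These bounds are also preserved by the rescaling
$\rho(w)\mapsto\rho(\lambda w)/\lambda$ with $\lambda\leq1$.

\begin{prop}\label{asymptotic}
Let $\Phi$ be $\rho$-harmonic on a half-disc centred on the boundary, at bounded distance from a flat
model. Then on a smaller half-disc
\[
|T|\leq Cy^{3/4},\qquad|\nabla T|+|\nabla(U-U_0)|\leq Cy^{-1/4}.
\]
The constant depends only on the half-discs, the distance and the bounds on $\rho$.
\end{prop}

\begin{proof}
Interior estimates \cite{GH} on discs of radius $y/2$ give $y|\nabla\Phi|\leq C$, and compactness in
$C^1$ after rescaling. We first show that $y|\nabla\Phi|\to1$ uniformly as $y\to0$. Rescale about a
sequence of points tending to the boundary, adding constants to $U$. Any limit is a $y$-harmonic map of
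the half-plane at bounded distance from a flat model, and it suffices to show that such a map has $T=0$
and $U-U_0$ constant.

Rescale this map again, about points where $|T|$ approaches its supremum. In the new limit the supremum is
attained. If it is nonzero, the first equation in \eqref{fermi} and the strong maximum principle make the
limit constant, which is impossible at bounded distance from a flat model. So $T=0$. Then $U-U_0$ is a
bounded harmonic function on $\R^3$, hence constant.

Now work where $|\nabla\Phi|^2\geq\frac34y^{-2}$ and $y$ is small. For a boundary point $w_0$, the functions
$y^{3/4}+|w-w_0|^2$ and $y^{-1/2}$ are supersolutions of the linear equation for $\sinh T$. The maximum
principle gives
\[
|\sinh T|\leq C\bigl(y^{3/4}+|w-w_0|^2\bigr)+\delta y^{-1/2}
\]
near $w_0$, for every $\delta>0$. Taking $w$ directly above $w_0$ bounds $T$, and interior estimates bound
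$\nabla T$. By \eqref{fermi}, the Laplacian of $U-U_0$ on $\R^3$ is
\[
-(\nabla\log\tilde\rho+2\tanh T\,\nabla T)\cdot\nabla U=O(y^{-5/4}).
\]
The Newtonian potential of this function has gradient $O(y^{-1/4})$, and it differs from $U-U_0$ by a bounded
harmonic function.
\end{proof}

\begin{prop}\label{necessary}
Let $\Phi$ be $\rho$-harmonic on $\D$, with $y|\nabla\Phi|$ bounded near the boundary, and adapted at all but
finitely many boundary points. Then $\phi(L)\leq\frac12$ for every $L$. If equality holds, the image of $\Phi$
lies in a geodesic, and so the labels lie on two lines.
\end{prop}

\begin{proof}
Let $L=\R v$. By Proposition~\ref{asymptotic}, $y\,\partial_y\ell_v(\Phi)$ tends to $1$ on the edges labelled in
$L$ and to $-1$ on the others. By dominated convergence,
\[
(1-2\phi(L))\oint\rho_1\,dx=\int_\D\divg\bigl(\rho\nabla\ell_v(\Phi)\bigr)
=\int_\D\rho\bigl(|\nabla\Phi|^2-|\nabla\ell_v(\Phi)|^2\bigr)\geq0.
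\]
Equality means that the image of $d\Phi$ is everywhere along the gradient of $\ell_v$.
\end{proof}

\begin{prop}\label{harmonic}
Let $m\in\bar\cU$ and let $\phi$ be admissible. Then there is a unique $\rho$-harmonic map $\Phi$ adapted at
every boundary point, provided that in case \textup{(ii)} we require $T=0$ and $U(0)=0$ in a fixed basis dual
to the two lines. It depends continuously on $(m,\phi)$ in $C^1_{\rm loc}$, and its distance from the models
is uniformly bounded for $\phi$ in a compact set.
\end{prop}

\begin{proof}
Choose a flat model at each corner. Near the middle of an edge, the models from its two ends have the form
$ye^{-\omega}(\xi_1+\chi\xi_2)^2+y^{-1}e^\omega\xi_2^2$, with $\omega$ and $\chi$ smooth in $(x,y^2)$.
Interpolate $\omega$ and $\chi$ by a cutoff in $x$, and extend smoothly over the disc. This gives a map
$\Phi_0$ with $|\nabla\Phi_0|^2=y^{-2}+O(1)$, whose tension for the weight $y$ is bounded near the boundary.
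So $|\divg(\rho\nabla\Phi_0)|\leq C(1-|z|)^{-1/4}$. By convexity of the distance in $\cH^2$, for any
$\rho$-harmonic $\Phi$ the function $d=\dist(\Phi,\Phi_0)$ satisfies
\begin{equation}\label{sub}
\divg(\rho\nabla d)\geq-C(1-|z|)^{-1/4}.
\end{equation}

In case (i), let $\Phi$ minimize $\frac12\int\rho|\nabla\Phi|^2$ on $\{y\geq\delta\}$ with boundary values
$\Phi_0$ \cite{HKW}. Put $F=\oint\rho_1\,dx$. Comparison with $\Phi_0$ shows that the energy is at most
$\frac12F\log(1/\delta)+C$. Above the edge $C_j$, for $\delta\leq y\leq y_0$, we use
\[
\tfrac12\rho|\nabla\Phi|^2\geq\rho_1\,\partial_y\ell_{v_j}(\Phi)-\frac{\rho_1^2}{2\rho},
\qquad\frac{\rho_1^2}{\rho}=\frac{\rho_1}y+O(y^{-1/4}).
\]
At $y=\delta$, the function $\ell_{v_j}(\Phi_0)-\log\delta$ is bounded above by an integrable function of $x$,
with logarithmic singularities at the corners. On integrating, the terms in $\log\delta$ cancel, and the energy
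$E$ of $\Phi$ on $\D_0$ satisfies
\[
E+\sum_j\int_{C_j}\rho_1\,\ell_{v_j}(\Phi(x,y_0))\,dx\leq C.
\]
By the Poincar\'e and trace inequalities there is $o\in\cH^2$ such that the means of $\dist(\Phi,o)$ over $\D_0$
and over $\Gamma$ are at most $C\sqrt E$. Hence
\[
E+F\sum_j\phi_j\ell_{v_j}(o)\leq C+C\sqrt E.
\]
The convex function $\sum\phi_j\ell_{v_j}$ has asymptotic slope $1-2\phi(L)>0$ towards each ideal point $L$, so it
is proper and bounded below. Thus $E$ and $o$ are bounded. By \eqref{sub} and the local maximum principle, $d$ is
bounded on $\{y\geq2y_0\}$. On the remaining annulus $d+Cy^{3/4}$ is a subsolution, so $d$ is bounded there too.
Letting $\delta\to0$ gives the required map.

The distance between two such maps is a bounded subsolution on $S^3$, hence constant. If it were positive, both
maps would take values in one geodesic, as $\cH^2$ is negatively curved. This is impossible, since in case (i)
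there are at least three lines.

In case (ii) choose $\Phi_0$ with $T=0$ and $U=U_0$. The equation for $U-U_0$ is linear, and its right hand side
has integral zero because the two lines carry equal flux. So it has a bounded solution on $S^3$, unique up to a
constant. In both cases continuity follows from uniqueness and the uniform bounds.
\end{proof}

\section{Regularity and the a priori bound}

By a \emph{solution} we now mean a smooth solution of \eqref{E1}--\eqref{E3} on $\D$, with $m\in\cB$ and
$\rho=0$ on the boundary, such that $\Phi$ is adapted everywhere if $t>0$.

\begin{prop}\label{regular}
A solution with $t=1$ is a toric cone metric. Also $\rho^2s$ is bounded, and
$|\nabla\psi_{v_j}|\leq Cy^{1/2}$ near any interior point of $C_j$.
\end{prop}

\begin{proof}
We give the proof at a corner; at other boundary points it is the same with one radial variable. Call a function
\emph{tame} if its gradient is $O(y^{-1/4})$. Tame functions are of class $C^{3/4}$ up to the boundary. We know
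that $\tilde\rho$, $T$ and $U-U_0$ are tame.

Put $w=\frac12(r_2+ir_1)^2$. The flat metric is $dr_1^2+dr_2^2+r_1^2\xi_1^2+r_2^2\xi_2^2$. Its quantities
$\nu_0,Y_0,\eta_0$ satisfy $d\log Y_0+\eta_0=0$ and $Y_0=2|w|y^{-1/2}$. By Proposition~\ref{asymptotic},
$\eta-\eta_0=O(y^{-1/4})$. So \eqref{sigma} shows that $\log(Y/Y_0)$ is tame, and $\rho^2s=\rho^{1/2}Y$ is bounded.
Since $m=\frac32\rho^{1/2}|\nabla\rho|^2/Y$, Schauder estimates on discs of radius $y/2$ show that $\nabla\rho$ is
tame. Hence so is $\nu-\nu_0$.

Near an interior point of $C_j$, Proposition~\ref{asymptotic} shows that the factors $P-a$ and $P-\bar b$ in
\eqref{dpsi}, for $v=v_j$, are $O(y^{-1/4})$, while $|P|$ is comparable to $1/y$. So $\nabla\psi_{v_j}=O(y^{1/2})$,
and $\psi_{v_j}$ has a constant boundary value, which defines $\beta_j$.

Let $\theta_1,\theta_2$ be the angles dual to the two vectors $v_j/\beta_j$ at the corner. Then
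\begin{equation}\label{corner}
g=e^{2(\nu-\nu_0)}g_{\R^4}+f_1r_1^2d\theta_1^2+f_2r_2^2d\theta_2^2+f_3r_1r_2\,d\theta_1d\theta_2.
\end{equation}
Here the $f_i$ are tame, $f_1$ vanishes on $r_1=0$, $f_2$ on $r_2=0$, and $f_3$ on both. In Cartesian coordinates
the first derivatives of $g$ are therefore $O(r_1^{-1/4}+r_2^{-1/4})$, so $g\in W^{1,p}$ for all $p<8$. The planes
$r_i=0$ can be cut off by functions whose gradients tend to zero in $L^{p'}$ for $p'<2$. Hence the Einstein
equation holds weakly across them. As we may take $p>4$, there are harmonic coordinates, in which $g$ is smooth
\cite{DK,Ta}. The torus acts by isometries, hence smoothly.
\end{proof}

This proof is local and its estimates are uniform. It applies equally to rescaled solutions and their Ricci-flat
limits.

\begin{prop}\label{apriori}
Every solution has $N_\pm\leq0$, and $\rho$ has exactly one critical point, a nondegenerate maximum. If this is the
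origin and $\rho(0)=1$, then
\[
\rho^{-1}\leq1+s\leq\rho^{-2},\qquad\rho\geq\tfrac12(1-|z|),\qquad m\leq96(1-|z|)^{-1/8}.
\]
In particular $m\in\cU$. For $t=1$, $\Phi$ is $1$-Lipschitz for the hyperbolic metric $g_\D$ of the disc.
\end{prop}

\begin{proof}
For $t=0$ the sign of $N_\pm$ is clear. Otherwise $A/s$ and $B/s$ tend to $t$ at the boundary, by
Proposition~\ref{asymptotic}. So $\limsup\rho^2N_\pm\leq0$ there; when $t=1$ this uses the boundedness of $\rho^2s$.
Suppose that $\max(\rho^2N_+,\rho^2N_-)$ has a positive maximum, attained by $\rho^2N_+$, say. At that point
$A\geq B$. Since $\cL\rho^{-2}=3\rho^{-2}$, we also have $\cL N_+\leq3N_+$ there. This contradicts \eqref{bochner}.

Thus $A,B\leq1+s$. At a critical point of $\rho$, \eqref{frame} shows that the Hessian of $\log\rho$ has eigenvalues
$-\frac34\pm\frac14|ab|<0$. The basins of the critical points under the gradient flow are therefore open. They are
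disjoint and cover $\D$, so there is only one.

By \eqref{ds}, $P\cdot\nabla\log(1+s)$ lies between $-2s$ and $-s$. So along the ascending gradient flow $\rho(1+s)$
does not increase and $\rho^2(1+s)$ does not decrease. Both equal $1$ at the origin, which gives the first
inequalities. In terms of $\hat h$ they imply
\[
1-\rho\leq|d\log\rho|^2_{\hat h}\leq1.
\]
Hence $\hat h$ is complete. Its distance $\hat d$ from the origin satisfies
\[
\log\frac1\rho\leq\hat d\leq\int_\rho^1\frac{du}{u\sqrt{1-u}}\leq\log\frac4\rho,
\]
where the upper bound comes from following a gradient line. By \eqref{khat}, $-\frac98\leq\hat K\leq-1$. The Schwarz
lemma of Ahlfors and Yau \cite{Ya}, applied in both directions, gives $\frac89g_\D\leq\hat h\leq g_\D$. Since
$2\sqrt{8/9}>\frac{15}8$, we deduce that
\[
\rho\geq\frac{1-|z|}{1+|z|},\qquad\rho^2\leq16(1-|z|)^{15/8}.
\]
The bound on $m$ follows from $m|dz|^2=\frac32\rho(1+s)^{-1}\hat h\leq\frac32\rho^2g_\D$. Finally, the operator norm
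of $d\Phi$ with respect to $h$ is $\frac12(|a|+|b|)\leq\sqrt{1+s}$, and $\hat h\leq g_\D$.
\end{proof}

\section{The fixed point problem}

\subsection{The map}
Given $\rho$ and $\Phi$, equations \eqref{E2} and \eqref{E3} overdetermine $\nu$. We impose \eqref{E3} inside
$\Gamma$, the tangential part of $\sigma=0$ on $\Gamma$, and its radial part outside. Three auxiliary parameters
$c=(c_0,c_1,c_2)$ correspond to the normalizations $\rho(0)=1$ and $d\rho(0)=0$.

Fix an admissible $\phi$ and $t\in[0,1]$. For $m\in\bar\cU$ we have $\rho$ and $\Phi$, and hence $\eta$ on
$\{y\leq2y_0\}$. On $\Gamma$ the function $-z\rho_z$ has positive real part. So we can write
\[
-\frac1{z\rho_z}=\mu e^H\quad\text{on }\Gamma,
\]
where $\mu>0$ and $H$ is holomorphic in $\D_0$, H\"older continuous up to $\Gamma$, with $\Real H(0)=0$. Define $Y>0$
on $\Gamma$ by requiring $\log Y$ to have mean $c_0$ and
\begin{equation}\label{circle}
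d\log Y+\eta+\frac{m\,d\rho}{|\nabla\rho|^2}=\mu\,(c_*+c_1\cos x+c_2\sin x)\,dx\quad\text{along }\Gamma.
\end{equation}
The constant $c_*$ is determined by periodicity. Extend $Y$ to $0<y\leq y_0$ by the linear equation
\begin{equation}\label{ode}
Y_y+Y\eta(\partial_y)+\tfrac32\rho^{1/2}\rho_y=0,
\end{equation}
and define $\nu$ there by $Y=\rho^{-1/2}e^{-2\nu}|\nabla\rho|^2$. Extend $\nu$ continuously to $\D_0$ by solving the
Dirichlet problem for \eqref{E3}. Finally put
\[
\cT_t(m,c)=\Bigl(\tfrac32\rho e^{2\nu},\ c+\bigl(\rho(0)-1,\nabla\rho(0)\bigr)\Bigr).
\]

By Proposition~\ref{asymptotic}, $|\eta|\leq1/2y+Cy^{-1/4}$. As $\rho_y>0$, \eqref{ode} gives $Y\geq C^{-1}y^{1/2}$.
So $\rho e^{2\nu}=\rho^{1/2}|\nabla\rho|^2/Y$ is bounded. It is also locally H\"older continuous, uniformly for
bounded $c$. Therefore $\cT_t\colon\bar\cU\times\R^3\to\cB\times\R^3$ is continuous and compact, jointly in $t$ and
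in $\phi$ ranging over a compact admissible set.

\begin{prop}\label{fixed}
The fixed points of $\cT_t$ are solutions with $\rho(0)=1$ and $d\rho(0)=0$, and they have $c_1=c_2=0$.
\end{prop}

\begin{proof}
At a fixed point \eqref{E1} holds and $m$ is locally H\"older continuous. So $\rho$ and $\Phi$ are locally
$C^{2,\gamma}$, and $\nu$ is $C^{1,\gamma}$ up to $\Gamma$ from each side and smooth in $\D_0$. By \eqref{bianchi},
$q$ is holomorphic in $\D_0$. By \eqref{sigma}, condition \eqref{circle} says that
\[
2\Imag(z^2qe^H)=c_*+c_1\cos x+c_2\sin x\quad\text{on }\Gamma.
\]
The left hand side is orthogonal to $1$, $\cos x$ and $\sin x$. So both sides vanish, and $q=0$ in $\D_0$.

Outside $\Gamma$, \eqref{ode} says that $\sigma=f\,dx$ for some $f$, and we have just seen that $f=0$ on $\Gamma$. By
\eqref{transport}, $f_y=-f\eta(\partial_y)$. So $f=0$, and $q=0$ everywhere. Near and outside $\Gamma$, equation
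\eqref{E2} now expresses $\nu_z$ in terms of $\rho$ and $\Phi$, and bootstrapping with \eqref{E1} gives smoothness.
Then \eqref{E3} follows from \eqref{bianchi}.
\end{proof}

By Proposition~\ref{apriori}, a fixed point has $m\in\cU$, and $Y$ is bounded above and below on $\Gamma$. So all
fixed points lie in $\Omega=\cU\times\{|c|<C\}$, for a constant $C$ independent of $t$ and $\phi$.

\begin{prop}\label{degree}
The Leray--Schauder degree of $I-\cT_t$ on $\Omega$ is $\pm1$.
\end{prop}

\begin{proof}
By homotopy invariance \cite{GD} we may take $t=0$. Then $\Phi$ plays no part, and $\sigma=d(Y+\rho^{3/2})$. At a
fixed point $Y=1-\rho^{3/2}$, so the first equation in \eqref{E1} says that
\[
J(\rho)=\int_0^\rho\frac{du}{1-u^{3/2}}
\]
is harmonic away from the origin. It is positive and vanishes on the boundary, so it is a multiple of $\log|z|$.
Since the maximum of $\rho$ is nondegenerate, $J(\rho)=-\frac43\log|z|$. Conversely this formula defines a smooth
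solution, which lies in $\cU$ by Proposition~\ref{apriori} and gives a fixed point. So there is exactly one.

The map $\cT_0$ is smooth, as \eqref{ode} integrates explicitly. Suppose $(\dot m,\dot c)$ is fixed by its derivative
at the fixed point. Then $\dot m$ is locally H\"older continuous and $\dot\rho=O(|z|^2)$. We differentiate the proof
of Proposition~\ref{fixed}. As $q$, $c_*$, $c_1$ and $c_2$ vanish at the fixed point, $\dot q$ is holomorphic in
$\D_0$ and satisfies the same boundary condition as before. So $\dot q=0$ there and $\dot c_1=\dot c_2=0$. The
variation of $Y+\rho^{3/2}$ is then constant on $\D_0$, hence everywhere by \eqref{ode}, and it vanishes at the origin.
It follows that the variation $\dot\rho/(1-\rho^{3/2})$ of $J(\rho)$ is harmonic on the punctured disc. It is bounded
and zero on the boundary, so $\dot\rho=0$. Thus $\dot m=0$ and $\dot c_0=0$. The fixed point is nondegenerate and has
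index $\pm1$.
\end{proof}

This completes the proof of Theorem~\ref{thma}.

\section{The cone angles}

From now on $t=1$, the labels are fixed, and solutions are normalized by $\rho(0)=1$ and $d\rho(0)=0$. Half-discs are
centred on the boundary and do not contain the origin of $\D$.

\begin{prop}\label{minimum}
For any solution and any $v\neq0$, the infimum of $\psi_v$ over a half-disc equals its infimum over the bounding
semicircle.
\end{prop}

\begin{proof}
Otherwise some nonempty sublevel set of $\psi_v$ in the half-disc misses the semicircle. At a point of this set where
$\rho$ is largest, $d\psi_v$ is a nonnegative multiple of $d\rho$. Put $\zeta_1=1-a/P$ and $\zeta_2=1-\bar b/P$. By
\eqref{dpsi}, $\zeta_1\zeta_2$ is real and at most $-3/s$. So $\zeta_1$ and $\bar\zeta_2$ lie on a line through $0$, on
opposite sides. Since $N_\pm\leq0$, both lie in the disc with centre $1$ and radius $\sqrt{1+1/s}$. The intersecting
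chords theorem gives $|\zeta_1\zeta_2|\leq1/s$, a contradiction.
\end{proof}

\subsection{Sequences of solutions}
Consider a sequence of solutions with arbitrary fluxes. We pass to subsequences freely. A \emph{scale} is either the
original coordinate $w$, with a base point $p\in\Gamma$, or a sequence of coordinates $(w-x_n)/\lambda_n$ with $x_n$ real
and $\lambda_n\to0$, with base point $p=i$. In the second case we also divide $g$ by $\lambda_n$, which does not change
$sG$ or $\beta_j$. At a given scale we may assume that $\rho$ and the corners converge, the latter possibly to infinity.
An edge is \emph{long} if its limit has nonempty interior. The scale is \emph{good} if the quadratic form $sG$ at $p$ stays
bounded above and below.

\begin{prop}\label{compact}
\textup{(i)} If $C_j$ is long, then $\log\beta_j^2-\psi_{v_j}(p)$ is bounded.

\textup{(ii)} At a good scale the solutions converge to an Einstein toric cone metric, which is Ricci-flat if
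$\lambda_n\to0$. Its edges are the limits of the long edges, consecutive ones being merged if their labels are parallel.
Away from the limits of the corners, the difference between $\psi_v$ and its limit tends to zero locally uniformly up to
the boundary.

\textup{(iii)} If the original scale is not good, there is a line $L$ with $\phi(L)\to\frac12$, such that
$\beta_i/\beta_l\to0$ for all long edges with $v_i\in L$ and $v_l\notin L$.
\end{prop}

\begin{proof}
(i) Apply an isometry of $\cH^2$ taking $\Phi(p)$ to the identity, and scale $v=v_j$ to have unit length. By the Lipschitz
bound, $\dist(\Phi,\Phi(p))\leq\log(1/y)+C$ locally near the boundary. The function $\ell_v(\Phi)-\log\rho$ is a
subsolution. For each term of the sequence it is bounded near interior points of $C_j$, and it is at most $2\log(1/y)+C$
uniformly. The local maximum principle bounds it uniformly from above near such points. So $\ell_v(\Phi)\leq\log y+C$.
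Together with the bound on the distance, this puts $\Phi$ at uniformly bounded distance from the edge model along the ray
from $\Phi(p)$ to $\R v$. The estimates of Propositions~\ref{asymptotic} and~\ref{regular} therefore hold uniformly.
Integrating \eqref{dpsi} from $p$ to the edge proves (i).

(ii) At a good scale $\Phi(p)$ and $\log(\rho s)(p)$ are bounded. The uniform estimates just obtained give the convergence.
It remains to see that the limit is adapted at a limit $w_0$ of corners, for then Proposition~\ref{regular} applies. Its
distance $d$ from the appropriate flat model satisfies \eqref{sub}, is $O(\log(1/y))$, and is locally bounded away from
$w_0$. The local maximum principle on balls of radius $\frac12|w-w_0|$ gives $d=O(\log(1/|w-w_0|))$. An isolated singularity
with this growth is removable for subsolutions in $\R^3$, so $d$ is bounded.

(iii) Here $\Phi(p)$ tends to an ideal point $L$. Then $\Phi(p)(v_i,v_i)/\Phi(p)(v_l,v_l)\to0$ for $v_i\in L$ and
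$v_l\notin L$, so the claim about the angles follows from (i). After moving $\Phi(p)$ to the identity, all the lines
$\R v_l\neq L$ converge to one line. The limit of $\Phi$ satisfies the hypotheses of Proposition~\ref{necessary}, by the
proof of (i). So $1-\lim\phi(L)\leq\frac12$, while $\phi(L)\leq\frac12$ throughout.
\end{proof}

\begin{prop}\label{balance}
Let $\cP$ be a nonempty compact convex set of admissible fluxes. Then there is a solution with flux $\phi\in\cP$ such that
\[
\textstyle\sum_j(\phi'_j-\phi_j)\log\beta_j\leq0\qquad\text{for all }\phi'\in\cP.
\]
\end{prop}

\begin{proof}
The triples $(m,c,\phi)$ for which $(m,c)$ is fixed by $\cT_1$ form a compact subset of $\Omega\times\cP$. The vector
$(\log\beta_j)$ is continuous on it, by the gradient bound in Proposition~\ref{regular}. Extend it to a continuous map
$u\colon\bar\Omega\times\cP\to\R^k$. Let $\pi$ be the nearest point projection to $\cP$, and consider
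\[
(m,c,\phi)\mapsto\bigl(\cT_1(m,c),\ \pi(\phi+u)\bigr).
\]
Deforming the second component linearly to a constant creates no fixed points over $\partial\Omega$. So the fixed point
index \cite{GD} is the degree of Proposition~\ref{degree}, and there is a fixed point. The equation $\pi(\phi+u)=\phi$ is
the stated inequality.
\end{proof}

Thus $\beta_l\leq\beta_i$ whenever a little flux can be moved from $C_i$ to $C_l$ without leaving $\cP$.

\begin{prop}\label{equal}
If \eqref{local} and \eqref{chain} hold, there is a solution with $\beta_1=\cdots=\beta_k$.
\end{prop}

\begin{proof}
\emph{Step 1.} We show that for each small $\eps>0$ there is a solution such that
\begin{equation}\label{kkt}
\phi_j\geq\eps\ \text{ for all }j,\qquad\beta_j=\beta:=\max_i\beta_i\ \text{ whenever }\phi_j>\eps.
\end{equation}
Suppose first that the labels lie on two lines. Apply Proposition~\ref{balance} to the admissible fluxes with all
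$\phi_j\geq\eps$. This gives \eqref{kkt} on each line separately, and adding a constant to $U$ makes the two maxima equal.

If there are at least three lines, define $\cP$ by $\phi_j\geq\eps$ and $\phi(L)\leq\frac12-\delta$. It suffices to show that
the last inequalities are strict for small $\delta$. If not, $\phi(L)=\frac12-\delta$ for a fixed $L$ along a sequence
$\delta\to0$. All edges are long at the original scale, and every other line has flux at most $\frac12+\delta-\eps$. Flux can
be moved from the edge of $L$ with the largest flux to any edge outside $L$. This excludes the conclusion of
Proposition~\ref{compact}(iii), so the original scale is good. The limit has at least three lines and $\phi(L)=\frac12$,
contrary to Proposition~\ref{necessary}.

\smallbreak\noindent
\emph{Step 2.} If all $\phi_j>\eps$ we are done. So suppose that $\phi_{j_0}=\eps$ for a fixed $j_0$ along a sequence
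$\eps\to0$. At the original scale every long edge has $\beta_j=\beta$. By Proposition~\ref{compact}, this scale is good, and
$\beta$ converges to a positive limit, which we also call $\beta$.

Consider any good scale at which $C_{j_0}$ shrinks to a point $w_0$. Let $C_{i+1},\ldots,C_{l-1}$ be all the edges shrinking to
$w_0$. The edges $C_i$ and $C_l$ are long, so $\beta_i=\beta_l=\beta$ by \eqref{kkt}. They are distinct, since no edge carries
more than half of the flux. Thus $2\leq l-i<k$. We apply Proposition~\ref{minimum} to a half-disc centred at $w_0$, pass to the
limit on its semicircle, and then let its radius tend to zero.

If $v_i$ and $v_l$ are parallel, then $w_0$ is an interior point of an edge of the limit, where $\psi_{v_{i+1}}$ tends to
$+\infty$. It follows that $\beta_{i+1}\to\infty$, which is absurd. So $w_0$ is a corner of the limit. For
$v=\alpha v_i+\alpha'v_l$, formula \eqref{corner} gives, as we approach this corner,
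\[
e^{\psi_v}=(1+o(1))\,\beta^2(\alpha^2r_1^2+\alpha'^2r_2^2)(r_1^{-2}+r_2^{-2})
\geq(1+o(1))\,\beta^2(|\alpha|+|\alpha'|)^2.
\]
Hence along the sequence of solutions, at any points tending to $w_0$,
\begin{equation}\label{lower}
\liminf\,sG(v,v)\geq\beta^2(|\alpha|+|\alpha'|)^2,
\end{equation}
uniformly for $v$ in the unit circle.

Now pass to the scale at which the union of $C_{i+1},\ldots,C_{l-1}$ is the unit interval. The edges $C_i$ and $C_l$ are still
long. So $sG$ is bounded above at the new base point, by Proposition~\ref{compact}(i), and it is bounded below by
\eqref{lower}. The new scale is therefore good. At least one edge of the run is now long. If $C_{j_0}$ is not, we repeat the
argument with a shorter run. After finitely many steps we reach a good scale at which $C_{j_0}$ is long. As it has the least
flux, all of $C_i,\ldots,C_l$ are then long.

\smallbreak\noindent
\emph{Step 3.} The limit at this scale is a Ricci-flat toric cone metric over the half-plane, with edges $C_i,\ldots,C_l$ and
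$N_\pm\leq0$. Its angles are positive and at most $\beta$, with equality on $C_i$ and $C_l$. By \eqref{chain}, or by
\eqref{local} if $l-i=2$, there is $j$ between $i$ and $l$ such that $v_j=\alpha v_i+\alpha'v_l$ with $|\alpha|+|\alpha'|\geq1$.
By \eqref{lower}, $\psi_{v_j}\geq\log\beta^2$ everywhere in the limit.

Take a semicircle over $C_j$ with ends in the interiors of $C_{j-1}$ and $C_{j+1}$. By Propositions~\ref{minimum}
and~\ref{compact}(ii), the infimum of $\psi_{v_j}$ on it is at most $\log\beta_j^2\leq\log\beta^2$. At both ends $\psi_{v_j}$
tends to $+\infty$. So $\psi_{v_j}$ attains its global minimum at an interior point of the half-plane. There
$(P-a)(P-\bar b)=0$, by the Ricci-flat form of \eqref{dpsi}, and so one of $N_\pm$ vanishes. Since $\cL N_\pm\geq0$, the strong
maximum principle shows that it vanishes identically.

Finally choose $n$, with $i<n<l$, for which $\beta_n$ is least. By \eqref{gauss},
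\[
|\Delta_{n-1,n+1}|\beta_n=|\Delta_{n-1,n}|\beta_{n+1}+|\Delta_{n,n+1}|\beta_{n-1}
\geq\bigl(|\Delta_{n-1,n}|+|\Delta_{n,n+1}|\bigr)\beta_n.
\]
This contradicts \eqref{local}, and proves the proposition and Theorem~\ref{thmb}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang,
\textit{The logarithmic Minkowski problem}, J. Amer. Math. Soc. \textbf{26} (2013) 831--852.

\bibitem{BL} K. Broder and R. A. Lafuente,
\textit{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.

\bibitem{CP} D. M. J. Calderbank and H. Pedersen,
\textit{Selfdual Einstein metrics with torus symmetry}, J. Diff. Geom. \textbf{60} (2002) 485--521.

\bibitem{CS} D. M. J. Calderbank and M. A. Singer,
\textit{Toric selfdual Einstein metrics on compact orbifolds}, Duke Math. J. \textbf{133} (2006) 237--258.

\bibitem{ChS} A. C.-P. Chu and D. Stern,
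\textit{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{Co} K. Corlette,
\textit{Flat $G$-bundles with canonical metrics}, J. Diff. Geom. \textbf{28} (1988) 361--382.

\bibitem{DK} D. DeTurck and J. Kazdan,
\textit{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981) 249--260.

\bibitem{GH} M. Giaquinta and S. Hildebrandt,
\textit{A priori estimates for harmonic mappings}, J. Reine Angew. Math. \textbf{336} (1982) 124--164.

\bibitem{GT} D. Gilbarg and N. S. Trudinger,
\textsl{Elliptic Partial Differential Equations of Second Order}, second edition, Springer, 1983.

\bibitem{GD} A. Granas and J. Dugundji, \textsl{Fixed Point Theory}, Springer, 2003.

\bibitem{HS} A. Haefliger and \'E. Salem,
\textit{Actions of tori on orbifolds}, Ann. Global Anal. Geom. \textbf{9} (1991) 37--59.

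\bibitem{HKW} S. Hildebrandt, H. Kaul and K.-O. Widman,
\textit{An existence theorem for harmonic mappings of Riemannian manifolds}, Acta Math. \textbf{138} (1977) 1--16.

\bibitem{LS0} M. Li and S. Sun,
\textit{Gravitational instantons and harmonic maps}, arXiv:2507.15284.

\bibitem{LS} M. Li and S. Sun,
\textit{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{Liu} T. Liu,
\textit{Toric Einstein $4$-manifolds with nonnegative sectional curvature}, arXiv:2311.04840.

\bibitem{OR} P. Orlik and F. Raymond,
\textit{Actions of the torus on $4$-manifolds I}, Trans. Amer. Math. Soc. \textbf{152} (1970) 531--559.

\bibitem{Oz} T. Ozuch,
\textit{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{St} A. Stancu,
\textit{The discrete planar $L_0$-Minkowski problem}, Adv. Math. \textbf{167} (2002) 160--174.

\bibitem{Ta} M. E. Taylor, \textsl{Tools for PDE}, Amer. Math. Soc., 2000.

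\bibitem{We} G. Weinstein,
\textit{On the Dirichlet problem for harmonic maps with prescribed singularities},
Duke Math. J. \textbf{77} (1995) 135--165.

\bibitem{Ya} S.-T. Yau,
\textit{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. \textbf{100} (1978) 197--203.

\end{thebibliography}

\end{document}
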